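# Decoupling in Unitary Ideals: Instance-Optimal Regret for Every Unitarily Invariant Norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** Motivated by online regression with matrix-valued covariates, this paper studies martingale decoupling for unitarily invariant norms. The decoupling constant of a norm is the smallest factor by which an online learner must exceed the Rademacher complexity of the observed data. We prove that the decoupling constant of any unitarily invariant norm is bounded by a function of its constant on diagonal matrices, with no dependence on the dimension. Thus a unitary ideal satisfies dyadic decoupling if and only if its symmetric sequence space does. No smoothness, convexity or reflexivity condition is imposed. The proof whitens rows and columns sequentially, bounds the singular values of the martingale one rank at a time, and combines the ranks through an inequality for rare events in lattices. We also determine exactly which weighted nuclear norms admit dimension-free instance-optimal regret.

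## 1. Introduction

We consider sums $S=\sum_{t\le T}\varepsilon_tG_t$, where the $\varepsilon_t$ are independent random signs and $G_t$ is *predictable*, that is, a function of $\varepsilon_1,\dots,\varepsilon_{t-1}$. Let $(\varepsilon_t')$ be an independent copy of the signs. The *decoupling constant* $D(X)$ of a normed space $X$ is the least $D$ such that

$$\mathbb E\Big\|\sum_t\varepsilon_tG_t\Big\|\le D\,\mathbb E\Big\|\sum_t\varepsilon'_tG_t\Big\|\tag{1}$$

for all $T$ and all predictable $X$-valued sequences. Inequalities of this kind go back to Garling (1990). They underlie one-sided estimates for vector-valued stochastic integrals (Cox and Veraar, 2011; Cox and Geiss, 2021).

They also govern online prediction. Suppose that a learner sees covariate matrices one at a time and competes with all coefficient matrices in the dual unit ball. Under random labels, no learner can have expected regret below the empirical Rademacher complexity of the covariates. Foster, Rakhlin and Sridharan (2017) showed that attaining this benchmark on every sequence is a matter of decoupling. Their bounds for the trace and spectral norms contain logarithmic factors in the dimension.

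Every unitarily invariant norm has the form $\|x\|_E=\|(s_1(x),\dots,s_n(x))\|_E$, where $E$ is a symmetric norm on $\mathbb R^n$ and the $s_i(x)$ are the singular values. Write $C_E$ for the resulting matrix space. Diagonal matrices show that $D(E)\le D(C_E)$. Is the matrix problem ever essentially harder than the diagonal one? This is the instance-optimal form of Warmuth's (2007) question on when there is a "free matrix lunch". Kakade, Shalev-Shwartz and Tewari (2012) gave a positive answer for worst-case bounds that come from strong convexity.

For decoupling, the standard route is the stronger UMD property, which covers the Schatten classes $S_p$ with $1<p<\infty$ (Bourgain, 1986). That route is closed for non-reflexive spaces, although some non-reflexive sequence spaces, such as $\ell_1$, satisfy (1). The noncommutative Khintchine inequality (Lust-Piquard and Pisier, 1991) describes the right side of (1) through a splitting of $(G_t)$ into row and column parts. However, this splitting depends on the whole sequence, so its parts do not define martingales. To our knowledge, the question for a general symmetric norm has remained open.

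### 1.1. Our Contributions

We answer the question for all symmetric norms. For an absolute constant $C$,

$$D(E)\le D(C_E)\le\exp\{C\,D(E)^4\}.$$

The proof has three components.

First, we construct a predictable whitening of rows and columns. Its cost is bounded in terms of the best splitting in hindsight. It yields an inequality for the distribution of the singular values of $S$ that does not involve any norm.

Second, we show that decoupling in a lattice makes conditionally rare events small in norm. This lets us combine estimates at different ranks, even though the norm may weight the ranks differently on every sample path.

Third, we bound a single factorization of $(G_t)$ by the right side of (1), for every symmetric norm that satisfies a dilation condition. That condition itself follows from $D(E)<\infty$.

As consequences, we obtain the corresponding equivalence for online regret and an explicit criterion for weighted nuclear norms.

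### 1.2. Organization and Notation

Section 2 introduces the whitening and the singular value inequality. Section 3 presents the main theorem and treats weighted nuclear norms. Section 4 gives the application to online regression, and Section 5 discusses limitations. The remaining proofs are in the supplement.

Matrices are complex and $n\times n$. Singular values are listed in nonincreasing order, and sequences are extended by zeros. We write $\|\cdot\|_p$ for Schatten norms, $\|x\|_{(j)}=\sum_{i\le j}s_i(x)$, and $\nu(x;s)=\#\{i:s_i(x)>s\}$. A *lattice norm* on $\mathbb R^n$ is a norm that is monotone in the absolute values of the coordinates. It is *symmetric* if it is also permutation invariant. We put $\mathcal F_t=\sigma(\varepsilon_1,\dots,\varepsilon_t)$ and

$$\operatorname{Rad}(G)=\mathbb E_{\varepsilon'}\Big\|\sum_t\varepsilon_t'G_t\Big\|_E .$$

The letter $C$ denotes absolute constants that may change between occurrences.

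We use the noncommutative Burkholder–Gundy inequality (Pisier and Xu, 1997), with the order of the constant given by Randrianantoanina (2002) and Junge and Xu (2005). There is an absolute $c_0\ge1$ such that, for all integers $m\ge1$ and all predictable Hermitian $B_t$,

$$\mathbb E\operatorname{tr}\Big(\sum_t\varepsilon_tB_t\Big)^{2m}\le(c_0m)^{2m}\,\mathbb E\operatorname{tr}\Big(\sum_tB_t^2\Big)^m.\tag{2}$$

## 2. The Two-sided Whitening

In this section and the next, the $G_t$ are Hermitian unless stated otherwise. We call $\alpha\succeq0$ a *factor* of $(G_t)$ if there are Hermitian $u_t$ with

$$G_t=\alpha u_t+u_t\alpha,\qquad\sum_tu_t^2\preceq I.\tag{3}$$

Factorizations of this type were used by Cadilhac (2019) to study Khintchine inequalities. A factor remains a factor if some of the $G_t$ are replaced by zero. For a random sequence, $\alpha$ and $u_t$ may depend on the whole path.

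Let $G(\tau)=G_t$ for $\tau\in(t-1,t]$, and define

$$L'(\tau)=G(\tau)L(\tau)^{-1}G(\tau),\qquad L(0)=I,\qquad\Lambda=L-I.\tag{4}$$

The solution is nondecreasing. It exists on $[0,T]$ because $L\succeq I$. If $(G_t)$ is predictable, then $L(\tau)$ is $\mathcal F_{t-1}$-measurable for $\tau\le t$.

Equation (4) is a one-pass version of the flip-flop update for Kronecker covariances (Dutilleul, 1999), with the row and column metrics identified. Related updates appear in Shampoo (Gupta, Koren and Singer, 2018) and its Kullback–Leibler variant (Lin et al., 2025).

Fix an integer $m\ge1$, and put

$$f(v)=\begin{cases}v^m,&0\le v\le1,\\1+\log v,&v>1,\end{cases}\qquad\qquad\psi(x)=\min(x^{1/2},x^m).$$

The next result is a two-sided analogue of the log-determinant potential bound of Azoury and Warmuth (2001).

**Proposition 2.1.** *For every factor $\alpha$ of $(G_t)$, we have $\operatorname{tr}f(\Lambda(T))\le160\operatorname{tr}f(16\alpha^2)$.*

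We use $L$ to split the sequence in three steps.

- **(B1)** Define the spectral filter $r(v)=\prod_{i=1}^mv/(v+i)$, and let $P(\tau)=I-r(\Lambda(\tau))$.
- **(B2)** Define the light part $B_t=\int_{t-1}^tP(\tau)G_tP(\tau)\,d\tau$.
- **(B3)** Define the heavy part $H_t=G_t-B_t$.

Both parts are predictable. The light part has bounded variance, and the heavy part is small in Frobenius norm after whitening. Because $r$ vanishes to order $m$ at zero, the many small directions of the data contribute little to the heavy part.

**Theorem 2.2.** *There is $K_m\in[1,e^{Cm}]$ with the following property. If $(G_t)$ is predictable and $\alpha$ is a factor of it on every path, then*

$$\mathbb E\,\nu(S;K_ms)\le1120\,\mathbb E\operatorname{tr}f(16\alpha^2/s^2)\qquad\text{for all }s>0,\tag{5}$$

*and*

$$\mathbb E\operatorname{tr}\psi(|S|/K_m)\le6720\,\mathbb E\operatorname{tr}\psi(4\alpha).\tag{6}$$

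## 3. The Transfer Theorem

### 3.1. The Main Result

We first record what decoupling implies for a lattice.

**Proposition 3.1.** *Let $F$ be a lattice norm on $\mathbb R^n$. Put $D=D(F)$, $k=\lceil64D^2\rceil$ and $\beta=50D^2$.*

*(i) If $x_1,\dots,x_N$ have disjoint supports and $N=2^{kl}$ for an integer $l\ge1$, then $N^{-1}\sum_i\|x_i\|_F\le2^{-l}\|\sum_ix_i\|_F$.*

*(ii) For predictable $g_t\in\mathbb R^n$, we have $\mathbb E\|\sum_t\varepsilon_tg_t\|_F\le\beta\,\mathbb E\|(\sum_tg_t^2)^{1/2}\|_F$, where the operations are coordinatewise.*

*(iii) Let $\lambda_l=2^{10l}$ for $l\in\mathbb Z$. For each $j$, let $\tau_{j,l}\in\{0,\dots,T,\infty\}$ be stopping times that are nondecreasing in $l$ and infinite for large $l$. Let $A_{j,l}\subset\{\tau_{j,l}\le T\}$ be $\mathcal F_{\tau_{j,l+1}}$-measurable events with $\Pr(A_{j,l}\mid\mathcal F_{\tau_{j,l}})\le\delta$. Put $\rho_j=\max\{\lambda_l:\tau_{j,l}\le T\}$, with $\max\emptyset=0$. If $\kappa=\log(2/\delta)\ge4\beta^2$, then*

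$$\mathbb E\Big\|\Big(\sum_l\lambda_l\mathbb 1_{A_{j,l}}\Big)_j\Big\|_F\le\frac{30\beta}{\sqrt\kappa}\,\mathbb E\|\rho\|_F.$$

For a symmetric norm $E$ and an integer $k\ge2$, consider the following condition.

- **(A$_k$)** $\|(x_{2^kj})_{j\ge1}\|_E\le\frac12\|x\|_E$ for every nonincreasing $x\ge0$.

A nonincreasing $x\ge 0$ dominates a sum of $2^k$ disjoint rearranged copies of $(x_{2^kj})_j$. Hence Proposition 3.1(i) shows that **(A$_k$) always holds with $k=\lceil64D(E)^2\rceil$.**

To measure a matrix at rank $j$, define

$$N_j(x)=\inf\Big\{\lambda>0:\sum_i\psi(s_i(x)/\lambda)\le j\Big\}.$$

Then $s_j(x)\le N_j(x)$, and $N_j(x)$ is nonincreasing in $j$.

**Proposition 3.2.** *Suppose that $E$ satisfies (A$_k$), and let $m=2k$. Every deterministic Hermitian sequence $(G_t)$ has a factor $\alpha$ with*

$$\|(N_j(\alpha))_j\|_E\le Cm^2\operatorname{Rad}(G).$$

Let $\sigma_j(t)$ be the infimum of $N_j(\alpha)$ over all factors $\alpha$ of $(G_1,\dots,G_t)$. This process is predictable and nondecreasing in $t$.

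**Proposition 3.3.** *For every $m\ge1$, every lattice norm $F$ and every predictable Hermitian sequence,*

$$\mathbb E\|(N_j(S))_j\|_F\le\exp\{C(D(F)^4+m)\}\,\mathbb E\|(\sigma_j(T))_j\|_F.$$

Combining these results gives the main theorem.

**Theorem 3.4.** *For every $n$ and every symmetric norm $E$ on $\mathbb R^n$,*

$$D(E)\le D(C_E)\le\exp\{C\,D(E)^4\}.$$

*The same bounds hold for real matrices.*

*Proof.* The lower bound follows from diagonal matrices. For the upper bound, first let $(G_t)$ be Hermitian, and take $k=\lceil64D(E)^2\rceil$ and $m=2k$. We have $\|S\|_E\le\|(N_j(S))_j\|_E$. Apply Proposition 3.3 with $F=E$, and then apply Proposition 3.2 on each path. This gives $\mathbb E\|S\|_E\le\exp\{CD(E)^4\}\,\mathbb E\operatorname{Rad}(G)$.

In general, write $G_t=G_t^{(1)}+iG_t^{(2)}$ with Hermitian parts. Each part has Rademacher average at most $\operatorname{Rad}(G)$, so only a factor of two is lost. Real matrices form a subspace that contains the real diagonal matrices. ∎

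**Remark.** Let $E$ be a symmetric sequence space in which the finitely supported sequences are dense. Finite matrices are then dense in the unitary ideal $C_E$. Letting $n\to\infty$ shows that $D(C_E)<\infty$ if and only if $D(E)<\infty$.

### 3.2. On Weighted Nuclear Norms

For weighted nuclear norms, condition (A$_k$) is sufficient as well as necessary. Let $w_1\ge\dots\ge w_n\ge0$ with $w_1>0$, and put

$$\|x\|_w=\sum_iw_is_i(x),\qquad W(j)=\sum_{i\le j}w_i.$$

Let $k(w)$ be the least integer $k\ge2$ such that $W(2^kj)\ge2W(j)$ whenever $1\le j\le n/2^k$.

**Theorem 3.5.** *The decoupling constant $D_w$ of $\|\cdot\|_w$ satisfies*

$$\sqrt{k(w)/65}\le D_w\le e^{Ck(w)}.$$

*Proof.* The norm is additive on nonincreasing nonnegative vectors, and these are positive combinations of indicators of initial segments. Hence (A$_k$) is equivalent to the inequality defining $k(w)$. It follows that $k(w)\le\lceil64D_w^2\rceil\le65D_w^2$.

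For the upper bound, apply Proposition 3.3 to the lattice norm $\|y\|_F=\sum_jw_j|y_j|$, omitting the indices with $w_j=0$. The scalar inequalities of Davis (1970) and Khintchine give $D(F)\le C$. This norm agrees with $\|\cdot\|_w$ on nonincreasing nonnegative vectors, such as $(N_j(\alpha))_j$. Proposition 3.2 with $m=2k(w)$, followed by the reduction to Hermitian parts, completes the proof. ∎

For example, the weights $w_i=i^{-\gamma}$ give a dimension-free constant for each $\gamma\in[0,1)$. The weights $w_i=1/i$ give $D_w\gtrsim\sqrt{\log n}$.

## 4. Application to Online Matrix Regression

At round $t$, a learner observes a real matrix $G_t$, predicts $\hat y_t\in\mathbb R$, and receives a convex 1-Lipschitz loss $\ell_t$. Its regret is

$$\sum_{t\le T}\ell_t(\hat y_t)-\inf_{\|V\|_{E^*}\le1}\sum_{t\le T}\ell_t(\langle V,G_t\rangle),$$

where $\|\cdot\|_{E^*}$ is the dual norm. Let $R_{\rm mat}(E)$ be the least $R$ such that, for every $T$, some deterministic learner has regret at most $R\operatorname{Rad}(G)$ on every sequence. Define $R_{\rm diag}(E)$ in the same way for diagonal covariates.

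**Theorem 4.1.** *For every symmetric norm $E$,*

$$R_{\rm diag}(E)\le R_{\rm mat}(E)\le\exp\{C\,R_{\rm diag}(E)^4\}.$$

*Proof.* By Theorem 3.4, it suffices to show that in either setting the best regret factor equals the decoupling constant $D$. We use the Burkholder method, as in Foster, Rakhlin and Sridharan (2017).

For predictable $G_t$ and losses $\ell_t(y)=-\varepsilon_ty$, the expected regret is $\mathbb E\|S\|_E$. Thus $R\ge D$.

Conversely, define

$$U_t(x;G_{1:t})=\sup\,\mathbb E\Big[\Big\|x+\sum_{s>t}\varepsilon_sG_s\Big\|_E-D\operatorname{Rad}(G_{1:T})\Big],$$

where the supremum is over predictable continuations. This function is convex in $x$. It is at most $\|x\|_E$, by (1) and because adding terms cannot decrease $\operatorname{Rad}$.

Given the state $x_{t-1}$, with $x_0=0$, put $U^\pm=U_t(x_{t-1}\pm G_t;G_{1:t})$ and predict $\hat y_t=(U^+-U^-)/2$. Choose $y_t\in[-1,1]$ with $-y_t\in\partial\ell_t(\hat y_t)$, and set $x_t=x_{t-1}+y_tG_t$. Convexity and the definition of $U_{t-1}$ give

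$$U_t(x_t;G_{1:t})\le\tfrac12(U^++U^-)+y_t\hat y_t\le U_{t-1}(x_{t-1};G_{1:t-1})+y_t\hat y_t.$$

Summing over $t$ yields $\|x_T\|_E-\sum_ty_t\hat y_t\le D\operatorname{Rad}(G)$. The left side bounds the regret. ∎

## 5. Discussion

This paper shows that dimension-free decoupling, and hence instance-optimal regret, passes from every symmetric norm to the associated matrix norm.

The result has three limitations. First, we do not claim that the exponential dependence on $D(E)$ is necessary. It enters through the filter in (B1) and through the choice of $\delta$ in Proposition 3.3. Second, we treat dyadic martingales, which are the ones relevant to Section 4, and not general tangent sequences. Third, the learner in Theorem 4.1 is defined through a value function, and we do not show that it can be computed efficiently.

## Supplement: Proofs

We use the standard singular value inequalities

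$$\nu(x+y;a+b)\le\nu(x;a)+\nu(y;b),\qquad\nu(xy;ab)\le\nu(x;a)+\nu(y;b).$$

We also use the following observation. Let $b\succeq0$ and let $u_t$ be as in (3). Then

$$U:=\sum_t(bu_t+u_tb)^2\preceq2b^2+2\sum_tu_tb^2u_t.$$

The map $x\mapsto\sum_tu_txu_t$ is a contraction on $S_1$ and on $S_\infty$, and hence on $S_m$. Therefore

$$\|U\|_\infty\le4\|b\|_\infty^2,\qquad\operatorname{tr}U^m\le4^m\operatorname{tr}b^{2m}.\tag{7}$$

### S1. Proof of Proposition 2.1

Put $a=\alpha\,\mathbb 1\{\alpha>1/4\}$ and $b=\alpha-a$. Let $U$ be as in (7), so that $U\preceq I/4$. On $(t-1,t]$, set $A(\tau)=au_t+u_ta$, and define

$$Q(\tau)=I+\int_0^\tau AL^{-1}A.$$

We have $G-A=bu_t+u_tb$ and $L\succeq I$. The inequality $(x+y)(x+y)^*\preceq2xx^*+2yy^*$ therefore gives, at all times,

$$L-I\preceq2(Q-I)+2U,\qquad Q-I\preceq2(L-I)+2U.\tag{8}$$

In particular, $Q/2\preceq L\preceq2Q$. With $Y=Q^{-1/2}AQ^{-1/2}$, it follows that

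$$\tfrac12Y^2\preceq Q^{-1/2}Q'Q^{-1/2}\preceq2Y^2.\tag{9}$$

Let $M=a^2$ and $J=Q^{1/2}(Q+M)^{-1}Q^{1/2}$, so that $0\preceq J\preceq I$. The function $\log\det Q-\log\det(Q+M)$ is nonpositive and starts at $-\log\det(I+M)$. By (9), its derivative is at least $\frac12\operatorname{tr}\{(I-J)Y^2\}$. Thus

$$\int_0^T\operatorname{tr}\{(I-J)Y^2\}\le2\log\det(I+M).$$

For $x,y\in[0,1]$, we have $1\le(1-x)+(1-y)+xy$. Applying this in an eigenbasis of $J$ gives

$$\|Y\|_2^2\le2\operatorname{tr}\{(I-J)Y^2\}+\operatorname{tr}(JYJY).$$

Since $Q\succeq I$,

$$\operatorname{tr}(JYJY)=\operatorname{tr}\{(Q+M)^{-1}A(Q+M)^{-1}A\}\le\|(I+M)^{-1/2}A(I+M)^{-1/2}\|_2^2\le4\|(I+M)^{-1/2}au_t\|_2^2.$$

The sum of the last expression over $t$ is at most $4\operatorname{tr}\{M(I+M)^{-1}\}\le4\log\det(I+M)$. Hence $\int_0^T\|Y\|_2^2\le8\log\det(I+M)$, and (9) gives

$$\log\det Q(T)\le16\log\det(I+a^2).$$

Let $q_i$ and $z_i$ be the ordered eigenvalues of $Q(T)-I$ and $U$. By (8) and Weyl's inequality, the eigenvalues of $\Lambda(T)$ with indices $2i-1$ and $2i$ are at most $\max(4q_i,4z_i)$. We have $f(4q)\le5\log(1+q)$ for all $q\ge0$, and $f(4z_i)=(4z_i)^m$. Using (7),

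$$\operatorname{tr}f(\Lambda(T))\le160\log\det(I+a^2)+2\operatorname{tr}(4b)^{2m}.$$

Finally, $\log(1+x^2)\le f(16x^2)$ for $x>1/4$, and $(4x)^{2m}=f(16x^2)$ for $x\le1/4$. ∎

### S2. Proof of Theorem 2.2

Write $\Gamma=\operatorname{tr}f(\Lambda(T))$, and let $S^H_t$ and $S^B_t$ be the partial sums of $\varepsilon_tH_t$ and $\varepsilon_tB_t$.

*The heavy part.* For Hermitian $x$, the quantity $\|L^{-1/2}xL^{-1/2}\|_2$ is nonincreasing in $L$. Let $X_t=L(t)^{-1/2}S^H_tL(t)^{-1/2}$. Since $L(t)$ and $H_t$ are predictable,

$$\mathbb E\|X_t\|_2^2\le\mathbb E\|X_{t-1}\|_2^2+\mathbb E\|L(t)^{-1/2}H_tL(t)^{-1/2}\|_2^2.$$

Put $Y=L^{-1/2}GL^{-1/2}$. We have $G-PGP=r(\Lambda)G+PG\,r(\Lambda)$, where $0\preceq P\preceq I$ and $P$ commutes with $L$. Jensen's inequality and monotonicity in $L$ give

$$\mathbb E\|X_T\|_2^2\le4\,\mathbb E\int_0^T\|r(\Lambda)Y\|_2^2=4\,\mathbb E\int_0^T\operatorname{tr}\{r(\Lambda)^2L^{-1}L'\}=4\,\mathbb E\operatorname{tr}\chi(\Lambda(T)),$$

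where $\chi(v)=\int_0^vr(z)^2(1+z)^{-1}dz$. Because $r(z)\le\min(1,z^m)$, we have $\chi\le f$. Since $S_T^H=L(T)^{1/2}X_TL(T)^{1/2}$,

$$\mathbb E\,\nu(S_T^H;2)\le\mathbb E\,\nu(X_T;1)+2\,\mathbb E\,\nu(\Lambda(T);1)\le6\,\mathbb E\Gamma.\tag{10}$$

*The light part.* Partial fractions give

$$1-r(v)=\sum_{i=1}^m\frac{c_i}{v+i},\qquad|c_i|=\frac{i^m}{(i-1)!\,(m-i)!},\qquad c:=\sum_i|c_i|\le m(2e)^m.$$

Also $0\le1-r(v)\le\min\{1,m^2/(1+v)\}$, so that $P^2\preceq m^2L^{-1}$. Let $R_i=(\Lambda+iI)^{-1}$. By Jensen's and the Cauchy–Schwarz inequalities,

$$\sum_tB_t^2\preceq\int_0^TPGP^2GP\preceq m^2\int_0^TPL'P\preceq m^2c\sum_i|c_i|\int_0^TR_iL'R_i.$$

Since $R_iL'R_i=-R_i'$, each integral on the right equals $i^{-1}I-R_i(T)$. This is at most $\Lambda(T)(I+\Lambda(T))^{-1}$. Thus $\operatorname{tr}(\sum_tB_t^2)^m\le(mc)^{2m}\Gamma$. By (2) and Markov's inequality,

$$\mathbb E\,\nu(S_T^B;c_0m^2c)\le\mathbb E\Gamma.\tag{11}$$

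*Conclusion.* Put $K_m=2+c_0m^2c$. Adding (10) and (11) and using Proposition 2.1 proves (5) for $s=1$. The general case follows by scaling.

To obtain (6), integrate (5) against $d\psi(s)$. The function $\psi$ satisfies

$$z^{1/2}\psi(x)\le\psi(zx)\le z^m\psi(x)\qquad(z\ge1).\tag{12}$$

With $\phi(y)=f(y^2)$, Fubini's theorem and (12) give

$$\int_0^\infty\phi(x/s)\,d\psi(s)=\int_0^\infty\psi(x/y)\phi'(y)\,dy\le\psi(x)\Big(\int_0^12my^{m-1}dy+\int_1^\infty2y^{-3/2}dy\Big)=6\psi(x).\qquad∎$$

### S3. Proof of Proposition 3.1

*Part (i).* We use the classical dyadic tree martingale. Let $l=1$, index the vectors by $\eta\in\{\pm1\}^k$, and put

$$g_t=\sum_\eta\eta_t\,\mathbb 1\{\eta_s=\varepsilon_s\text{ for all }s<t\}\,x_\eta,\qquad t\le k.$$

In $\sum_t\varepsilon_tg_t$, the coefficient of $x_\varepsilon$ is $k$. In $\sum_t\varepsilon_t'g_t$, every coefficient is at most $2\max_{t\le k}|\sum_{s\le t}\varepsilon_s\varepsilon_s'|$ in absolute value. By Doob's inequality, this bound has mean at most $4\sqrt k$. Therefore

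$$k\cdot2^{-k}\sum_\eta\|x_\eta\|_F\le4D\sqrt k\,\Big\|\sum_\eta x_\eta\Big\|_F.$$

This proves the case $l=1$. The general case follows by grouping the vectors and iterating.

*Part (ii).* Let $A$ be a random set of indices with $\Pr(j\in A)\le2^{-kl}/2$ for every $j$. Take $2^{kl}$ independent copies $A_i$, and let $A_i'$ consist of the points of $A_i$ that lie in no other copy. The sets $A_i'$ are disjoint, and $\mathbb E[\mathbb 1_{A_i'}\mid A_i]\ge\frac12\mathbb 1_{A_i}$. By Jensen's inequality and (i), for every fixed $x$,

$$\mathbb E\|x\mathbb 1_A\|_F\le2^{1-l}\|x\|_F.\tag{13}$$

Now fix $(g_t)$, and put $\xi=\sum_t\varepsilon_t'g_t$ and $x=(\sum_tg_t^2)^{1/2}$. Hoeffding's inequality gives

$$\Pr(|\xi_j|>2l\sqrt k\,x_j)\le2e^{-2l^2k}\le2^{-kl}/2.$$

Moreover, $|\xi_j|\le2\sqrt k\,x_j\,(1+\sum_{l\ge1}\mathbb 1\{|\xi_j|>2l\sqrt k\,x_j\})$. Thus (13) gives $\mathbb E\|\xi\|_F\le6\sqrt k\|x\|_F$. The claim follows from (1), since $6D\sqrt k\le\beta$.

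*Part (iii).* We use a pathwise identity of the kind that underlies the trajectorial Doob inequalities of Acciaio et al. (2013). Fix $j$ and $l$, drop them from the notation, and work on $\{\tau\le T\}$. All quantities below are set to zero off this event. For $t\ge\tau$, put

$$Z_t=\delta+\Pr(A\mid\mathcal F_t),\qquad Z_t^*=\max_{\tau\le s\le t}Z_s,\qquad x_t=Z_t/Z_t^*.$$

For $t>\tau$, put

$$d_t=(Z_t-Z_{t-1})/Z^*_{t-1},\qquad y_t=x_{t-1}+d_t.$$

Then $d_t$ is $\varepsilon_t$ times a predictable quantity, and it vanishes after time $\tau_{j,l+1}$. We also have $x_\tau=1$, $y_t\in[0,2]$ and $x_t=\min(y_t,1)$. Define

$$M=\sum_td_t,\qquad M'=\sum_tx_{t-1}d_t,\qquad\Delta=\sum_t(y_t-1)_+.$$

Since $Z_t^*/Z_{t-1}^*=\max(y_t,1)$, the quantity $\Delta$ lies between $\log(Z_T^*/Z_\tau)$ and twice this number. Hence

$$\tfrac\kappa2\,\mathbb 1_A\le\Delta\le2\kappa.$$

We have $d_t=x_t-x_{t-1}+(y_t-1)_+$. We also have $d_t^2=y_t^2-x_{t-1}^2-2x_{t-1}d_t$ and $y_t^2\le x_t^2+3(y_t-1)_+$. Summing over $t$ gives

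$$\Delta\le M+1,\qquad\sum_td_t^2\le3\Delta-2M'.\tag{14}$$

Now restore the indices. For fixed $j$, different values of $l$ use disjoint time intervals. The martingale $(\sum_l\lambda_lM_{j,l})_j$ therefore has square function $\zeta$, where $\zeta_j^2=\sum_l\lambda_l^2\sum_td_{j,l,t}^2$. The martingale $(\sum_l\lambda_lM'_{j,l})_j$ has square function at most $\zeta$.

Put $V_j=\sum_l\lambda_l(3\Delta_{j,l}-2M'_{j,l})$. By (14), every term of this sum is nonnegative and $\zeta_j^2\le\rho_jV_j$. Thus

$$\zeta\le\tfrac12(\sqrt\kappa\,\rho+V/\sqrt\kappa).$$

Since $\sum_l\lambda_l\mathbb 1\{\tau_{j,l}\le T\}\le2\rho_j$, part (ii) gives

$$\mathbb E\|V\|_F\le12\kappa\,\mathbb E\|\rho\|_F+2\beta\,\mathbb E\|\zeta\|_F.$$

As $\sqrt\kappa\ge2\beta$, these two bounds imply $\mathbb E\|\zeta\|_F\le13\sqrt\kappa\,\mathbb E\|\rho\|_F$. Finally, (14) gives

$$\tfrac\kappa2\sum_l\lambda_l\mathbb 1_{A_{j,l}}\le\Big|\sum_l\lambda_lM_{j,l}\Big|+2\rho_j.$$

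Another application of (ii) bounds the desired expectation by $2\kappa^{-1}(13\beta\sqrt\kappa+2)\,\mathbb E\|\rho\|_F$. This is at most $30\beta\kappa^{-1/2}\,\mathbb E\|\rho\|_F$. ∎

### S4. Proof of Proposition 3.2

*Step 1: averaging operators.* For nonincreasing $x\ge0$ and $q\ge2k$, put

$$(\Theta_qx)_j=\Big(j^{-1}\sum_{i>j}x_i^q\Big)^{1/q}.$$

Splitting the sum at the indices $2^{kl}j$ gives $(\Theta_qx)_j\le\sum_{l\ge0}2^{k(l+1)/q}x_{2^{kl}j}$. Iterating (A$_k$), we obtain

$$\|\Theta_qx\|_E\le\sum_{l\ge0}2^{(l+1)/2}2^{-l}\|x\|_E\le5\|x\|_E.\tag{15}$$

Next, put $h_j=(j^{-1}\sum_{i\le j}x_i^{1/2})^2$. The Cauchy–Schwarz inequality gives $h_j\le2j^{-3/2}\sum_{i\le j}i^{1/2}x_i$. The matrix on the right has row and column sums at most 6, so $\|h\|_E\le6\|x\|_E$.

In the definition of $N_j$, use $\psi(z)\le z^{1/2}$ for $i\le j$ and $\psi(z)\le z^m$ for $i>j$. This gives $N_j(\operatorname{diag}x)\le4h_j+4(\Theta_mx)_j$. Therefore

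$$\|(N_j(\alpha))_j\|_E\le44\|\alpha\|_E\qquad\text{for every }\alpha\succeq0.\tag{16}$$

*Step 2: the factor.* Maximize $\sum_t\operatorname{tr}(G_tu_t)$ over Hermitian $u_t$ with $\sum_tu_t^2\preceq I$. This convex problem is strictly feasible. Its Lagrange multiplier $\alpha\succeq0$ satisfies (3) and $\alpha\sum_tu_t^2=\alpha$.

Fix $j$, and let $\Pi$ project onto eigenvectors for the $j$ largest eigenvalues of $\alpha$. Put

$$v_t=\Pi u_t+u_t\Pi,\qquad Z=\sum_t\varepsilon_t'v_t,\qquad S'=\sum_t\varepsilon_t'G_t.$$

Then

$$\mathbb E\operatorname{tr}(ZS')=2\sum_t\operatorname{tr}(\Pi\alpha u_t^2)+2\sum_t\operatorname{tr}(\Pi u_t\alpha u_t)\ge2\|\alpha\|_{(j)}.\tag{17}$$

The matrix $Z$ has rank at most $2j$. By (7), $\sum_tv_t^2\preceq4I$ and $\mathbb E\operatorname{tr}Z^2\le4j$. Moreover,

$$\mathbb EZ^4=\sum_{s,t}\big(v_s^2v_t^2+v_sv_tv_sv_t+v_sv_t^2v_s\big)-2\sum_tv_t^4\preceq48I,$$

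because each of the three double sums has norm at most $\|\sum_tv_t^2\|_\infty^2$.

*Step 3: truncation.* As in Haagerup and Musat (2007), we truncate the test matrix. For $\theta\ge14$, let $Z^\flat=Z\,\mathbb 1\{|Z|\le\theta\}$ and $Z^\sharp=Z-Z^\flat$. The rank bound gives

$$\operatorname{tr}(Z^\flat S')\le2\theta\|S'\|_{(j)}.$$

Write $S'=S'_a+S'_b$, where the two terms are obtained by replacing $\alpha$ in (3) with $a=\Pi\alpha$ and $b=\alpha-a$. We have $\mathbb E(Z^\sharp)^2\preceq48\theta^{-2}I$ and $\mathbb E(\sum_t\varepsilon_t'u_t)^2\preceq I$. The operator Cauchy–Schwarz inequality therefore gives

$$|\mathbb E\operatorname{tr}(Z^\sharp S'_a)|\le14\theta^{-1}\operatorname{tr}a\le\|\alpha\|_{(j)}.$$

Let $q=2m\ge4$, and let $q'$ be its conjugate exponent. Then $\mathbb E\operatorname{tr}|Z^\sharp|^{q'}\le4j\theta^{q'-2}$. By (2) and (7), $(\mathbb E\|S_b'\|_q^q)^{1/q}\le2c_0m\|b\|_q$. Hölder's inequality gives

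$$|\mathbb E\operatorname{tr}(Z^\sharp S'_b)|\le8c_0m\theta^{-1/2}\,j\,(\Theta_qs(\alpha))_j.$$

Substitute the last three bounds into (17). Since $\Theta_qs(\alpha)$ is nonincreasing, we obtain, for every $j$,

$$\sum_{i\le j}s_i(\alpha)\le\sum_{i\le j}\Big\{2\theta\,\mathbb Es_i(S')+8c_0m\theta^{-1/2}(\Theta_qs(\alpha))_i\Big\}.$$

Ky Fan's dominance theorem and (15) imply

$$\|\alpha\|_E\le2\theta\operatorname{Rad}(G)+40c_0m\theta^{-1/2}\|\alpha\|_E.$$

Taking $\theta=(80c_0m)^2$ gives $\|\alpha\|_E\le4\theta\operatorname{Rad}(G)$. The claim now follows from (16). ∎

### S5. Proof of Proposition 3.3

We use a good-$\lambda$ argument (Burkholder, 1973) at each rank, and combine the ranks through Proposition 3.1(iii).

The inequality $s_{2i-1}(x+y)\le s_i(x)+s_i(y)$ and (12) give

$$N_j(x+y)\le32\max\{N_j(x),N_j(y)\}.\tag{18}$$

Since $\|u_t\|_\infty\le1$ in (3), it follows that $N_j(G_t)\le32\sigma_j(t)$.

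Let $S_t$ denote the partial sums of $S$, and let $\lambda_l=2^{10l}$. For $0<\eta\le1/(32K_m)$, define

$$\tau_{j,l}=\min\{t:N_j(S_t)>\lambda_l\},\qquad A_{j,l}=\{\tau_{j,l+1}\le T,\ \sigma_j(\tau_{j,l+1})\le\eta\lambda_l\}.$$

Fix $j$ and $l$, and consider the predictable sequence

$$\widetilde G_t=G_t\,\mathbb 1\{\tau_{j,l}<t\le\tau_{j,l+1},\ \sigma_j(t)\le\eta\lambda_l\},\qquad\widetilde S=\sum_t\varepsilon_t\widetilde G_t.$$

On every path, this sequence has a factor $\alpha$ with $N_j(\alpha)\le2\eta\lambda_l$. Apply (6) to $\widetilde G/(8\eta\lambda_l)$, conditionally on $\mathcal F_{\tau_{j,l}}$. This gives

$$\mathbb E\Big[\operatorname{tr}\psi\Big(\frac{|\widetilde S|}{8K_m\eta\lambda_l}\Big)\,\Big|\,\mathcal F_{\tau_{j,l}}\Big]\le6720\,j.\tag{19}$$

On $A_{j,l}$, with $\tau=\tau_{j,l}$, we have

$$S_{\tau_{j,l+1}}=S_{\tau-1}+\varepsilon_\tau G_\tau+\widetilde S.$$

The first two terms on the right have $N_j$ at most $\lambda_l$, whereas the left side has $N_j$ greater than $2^{10}\lambda_l$. By (18), $N_j(\widetilde S)>\lambda_l$, so that $\operatorname{tr}\psi(|\widetilde S|/\lambda_l)>j$. Combining (12), (19) and Markov's inequality yields

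$$\Pr(A_{j,l}\mid\mathcal F_{\tau_{j,l}})\le\delta:=6720\,(8K_m\eta)^{1/2}.$$

Put $N_j^*=\max_tN_j(S_t)$. If $N_j^*>0$, choose $l$ with $\lambda_{l+1}<N_j^*\le\lambda_{l+2}$. Then either $A_{j,l}$ occurs or $\sigma_j(T)>\eta\lambda_l$. In all cases,

$$N_j^*\le2^{20}\sum_l\lambda_l\mathbb 1_{A_{j,l}}+2^{20}\eta^{-1}\sigma_j(T).$$

Let $\beta=50D(F)^2$, and choose $\eta$ so that $\log(2/\delta)=(60\cdot2^{20}\beta)^2$. This choice satisfies $\eta\le1/(32K_m)$ and $\eta^{-1}\le\exp\{C(D(F)^4+m)\}$. Since $\rho_j\le N_j^*$, Proposition 3.1(iii) gives

$$\mathbb E\|N^*\|_F\le\tfrac12\,\mathbb E\|N^*\|_F+2^{20}\eta^{-1}\,\mathbb E\|\sigma(T)\|_F.$$

The probability space is finite, so the first term on the right can be absorbed. ∎
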